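\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\ue}{u^{\varepsilon}}
\newcommand{\pe}{p^{\varepsilon}}
\newcommand{\ve}{v^{\varepsilon}}
\newcommand{\qe}{q^{\varepsilon}}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E_\phi}
\newcommand{\Oc}{\mathcal O}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Suitable solutions by artificial compressibility]{Suitable weak solutions to the 3D Navier-Stokes equations by artificial compressibility: no-slip conditions, rough domains and Fourier-Galerkin truncation}
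\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pressure stabilization and penalty approximations of the 3D Navier-Stokes equations converge to weak solutions which are suitable up to the boundary. This holds in every bounded Lipschitz domain, with no-slip, slip or mixed conditions, and for arbitrary $L^2$ data. For pressure stabilization we also obtain an interior result in every bounded domain. On the torus we show that suitability survives the Fourier-Galerkin truncation to $|k|\le N$, including for the classical incompressible Galerkin scheme.
\end{abstract}

\maketitle

\section{Introduction}
Fix $T>0$ and a bounded domain $\Omega\subset\R^3$ with boundary $\Gamma$. Unless otherwise stated, $\Omega$ is Lipschitz. We study the Navier-Stokes equations
\begin{equation}\label{eq:nse}
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad \dive u=0\qquad\text{in }\Omega\times(0,T),
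\end{equation}
for a fluid which adheres to a measurable set $\Gamma_0\subset\Gamma$ and slips elsewhere:
\begin{equation}\label{eq:bc}
u=0\ \text{ on }\Gamma_0,\qquad u\cdot n=0,\quad \big(2(\D u)n+\gamma u\big)_{\rm tan}=0\ \text{ on }\Gamma\setminus\Gamma_0 .
\end{equation}
Here $\D u$ is the symmetric gradient, $n$ is the outer normal and $0\le\gamma\in L^\infty(\Gamma)$. The choice $\Gamma_0=\Gamma$ is the Dirichlet problem.

The partial regularity theory of Caffarelli, Kohn and Nirenberg~\cite{CKN} concerns \emph{suitable} weak solutions, those which satisfy the local energy inequality
\begin{equation}\label{eq:gen}
\partial_t\frac{|u|^2}{2}+\dive\Big(\Big(\frac{|u|^2}{2}+p\Big)u\Big)-\Delta\frac{|u|^2}{2}+|\nabla u|^2\le0 .
\end{equation}
It is not known whether every Leray-Hopf solution is suitable, so the question has to be asked for each approximation scheme. Positive answers are known for a class of finite element methods~\cite{G06,G07}, for the Voigt model in smooth domains~\cite{BSV}, and for the hyperbolic artificial compressibility method in $\R^3$~\cite{DS}. For the Fourier-Galerkin method the question goes back to Beir\~ao da Veiga~\cite{Bei}. The results we know of are conditional~\cite{BCI} or add a regularization tied to the number of modes~\cite{BSV}.

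We consider the artificial compressibility system
\begin{equation}\label{eq:app}
\begin{aligned}
\partial_t\ue+nl(\ue,\ue)-2\dive\D\ue+\nabla\pe&=0,\\
\alpha\pe-\beta\Delta\pe+\dive\ue&=0,
\end{aligned}
\end{equation}
where $nl(w,u):=(w\cdot\nabla)u+\frac12u\dive w$. The parameters $\alpha=\alpha_\e$ and $\beta=\beta_\e$ are any non-negative numbers with $\alpha+\beta=\e$. We impose~\eqref{eq:bc} on $\ue$, together with $\beta\partial_n\pe=0$ on $\Gamma$, $\int_\Omega\pe=0$ and $\ue(0)=\ue_0$. The case $\alpha=0$ is pressure stabilization~\cite{BP}, and $\beta=0$ is the penalty method~\cite{Tem}.

Berselli and Spirito~\cite{BS} proved that the limits of~\eqref{eq:app} satisfy~\eqref{eq:gen} inside $\Omega$ when $\alpha=0$, $\Gamma_0=\emptyset$, $\gamma=0$, the domain is $C^{1,1}$, and the data are divergence-free and bounded in $H^1$. Following~\cite{BMR}, they bound $\pe$ in $L^{5/3}$ by testing the momentum equation with a gradient, which is possible only under slip conditions. Our main theorem removes these restrictions and reaches the boundary. The definitions are in Section~\ref{sec:Pre}, and $P$ is the Leray projector.

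\begin{theorem}\label{teo:main}
Let $\Omega$ be a bounded Lipschitz domain and let $\ue_0\to u_0$ in $L^2(\Omega)$. Write $u_0=Pu_0+\nabla q_0$ with $\int_\Omega q_0=0$. Let $(\ue,\pe)$ be weak solutions of~\eqref{eq:app}. Then, with $C=C(\Omega,\gamma,T)$,
\begin{equation}\label{eq:m1}
\int_0^T\|\pe\|_2\,dt\le C\big(\|\ue_0\|_2+\|\ue_0\|_2^2\big).
\end{equation}
Along a subsequence, as $\e\to0$,
\begin{gather}
\ue\to u\ \text{ strongly in }L^3(\Omega\times(0,T))\text{ and weakly in }L^2(0,T;H^1(\Omega)),\label{eq:m2}\\
\int_0^T(\pe,g)\,dt\to\int_0^T(p,g)\,dt+(q_0,g(0))\qquad\forall\,g\in C([0,T];L^2(\Omega)),\label{eq:m3}
\end{gather}
where $(u,p)$ is a weak solution of~\eqref{eq:nse}-\eqref{eq:bc} with initial datum $Pu_0$ which is suitable up to the boundary.
\end{theorem}

\begin{remark}
The time exponent in~\eqref{eq:m1} is optimal for these data. If $q_0\ne0$, the Dirac mass in~\eqref{eq:m3} shows that $\pe$ is unbounded in $L^r(0,T;L^1(\Omega))$ for every $r>1$. If $\Omega$ is smooth and $\Gamma_0=\Gamma$, the limit pressure belongs to $L^{5/3}(\Omega\times(t_0,T))$ for all $t_0>0$ by~\cite{SvW}, so the limit is also suitable in the usual sense there.
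\end{remark}

In an arbitrary domain no integrable pressure is known to exist, and~\eqref{eq:gen} is replaced by the inequality of Wolf~\cite{Wolf} (see also~\cite{CW}), which still yields partial regularity.

\begin{theorem}\label{teo:any}
Let $\Omega$ be any bounded domain, let $\Gamma_0=\Gamma$ and $\alpha=0$, and let $\ue_0\to u_0$ in $L^2(\Omega)$. Let $(\ue,\pe)$ be weak solutions of~\eqref{eq:app}. Along a subsequence~\eqref{eq:m2} holds, where $u$ is a distributional solution of~\eqref{eq:nse} with datum $Pu_0$ which satisfies the energy inequality and Wolf's local energy inequality~\eqref{eq:wolf}.
\end{theorem}

In both theorems the approximate solutions satisfy a local energy inequality of their own. Galerkin truncation destroys this property, but on $\T^3=(\R/2\pi\Z)^3$ the limit recovers it. Let $S_N$ be the projection on the Fourier modes $|k|\le N$. Given $\e_N\ge0$ and a divergence-free $u_0\in L^2(\T^3)$, let $u^N=S_Nu^N$ and $p^N=S_Np^N$, with $\int p^N=0$, solve
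\begin{equation}\label{eq:gal}
\begin{gathered}
\partial_tu^N+S_N\,nl(u^N,u^N)-2\dive\D u^N+\nabla p^N=0,\\
\dive u^N=\e_N\Delta p^N,\qquad u^N(0)=S_Nu_0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{teo:gal}
Let $\e_N\to0$ at any rate. Every subsequence of $(u^N,p^N)$ has a further subsequence which converges, as in~\eqref{eq:m2} and weakly in $L^{4/3}(0,T;L^2)$ respectively, to a Leray-Hopf solution $(u,p)$ of~\eqref{eq:nse} with $p\in L^{5/3}(\T^3\times(0,T))$ which satisfies~\eqref{eq:gen}.
\end{theorem}

The choice $\e_N=0$ is allowed. It answers the question of~\cite{Bei,BCI}, recalled in~\cite{BS}, for the Galerkin method built on the eigenspaces of the Stokes operator on $\T^3$.

The difficulty in Theorem~\ref{teo:main} is the pressure. An $L^p$ theory is available for pressure stabilization in smooth domains~\cite{KM} and for the Dirichlet Stokes operator in Lipschitz domains~\cite{Shen,Tol}, but neither covers our setting. The estimates of~\cite{G07,BSV} have negative order in time and require a smooth boundary. We use only self-adjointness in $L^2$. The projection $P\psi$ of an $H^1$ field has half a derivative in an $\ell^\infty$ Besov sense, while the convective term loses half a derivative in the dual $\ell^1$ sense. These two endpoints match, and maximal $L^1$ regularity in the spirit of Da Prato and Grisvard~\cite{DG} closes the estimate.

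For Theorem~\ref{teo:gal}, the energy inequality shows that the truncation error is bounded. We show that it vanishes by using the equation for the outermost modes and the curvature of the sphere.

We do not treat the hyperbolic scheme $\e\partial_tp+\dive u=0$ or truncation to cubes. Nor do we decide whether~\eqref{eq:m1} improves in Lipschitz domains for well-prepared data.

\subsection*{Plan of the paper}
Section~\ref{sec:Pre} contains definitions and tools. The pressure is estimated in Section~\ref{sec:ape}. Theorems~\ref{teo:main}, \ref{teo:any} and~\ref{teo:gal} are proved in Sections~\ref{sec:proof}, \ref{sec:any} and~\ref{sec:gal}.

\section{Preliminaries}\label{sec:Pre}
We write $(\cdot,\cdot)$ for the $L^2$ product, $\|\cdot\|_r$ and $\|\cdot\|_{1,2}$ for the norms of $L^r$ and $H^1$, and $L^r(X)$ for $L^r(0,T;X)$. The symbol $\iint$ denotes integration over space and time, and $L^2_0$ is the space of $L^2$ functions with zero mean. Let $\V$ be the set of divergence-free fields in $C_c^\infty(\Omega)$ and $H$ its closure in $L^2$. Then $P$ is the orthogonal projection on $H$, and $Q=I-P$ projects on gradients. Set
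\begin{gather*}
W=\{z\in H^1(\Omega)^3:\ z\cdot n=0\text{ on }\Gamma,\ z=0\text{ on }\Gamma_0\},\qquad V=W\cap H,\\
a(u,z)=2(\D u,\D z)+\int_\Gamma\gamma\,u\cdot z\,dS,\qquad [\psi]=\|\psi\|_2^{1/2}\|\psi\|_{1,2}^{1/2}.
\end{gather*}
Thus $V$ consists of the divergence-free fields in $W$. Korn's inequality gives $\|z\|_{1,2}^2\le C(\|z\|_2^2+a(z,z))$. A bound for $u$ in $L^\infty(L^2)\cap L^2(H^1)$ implies bounds for $u$ in $L^{10/3}(L^{10/3})$ and for $nl(u,u)$ in $L^2(L^1)\cap L^{4/3}(L^{6/5})$.

Let $L$ be minus the Neumann Laplacian on $L^2_0$, with eigenvalues $0<\lambda_1\le\lambda_2\le\dots$ and orthonormal eigenfunctions $e_j$. We write $g_j=(g,e_j)$. The second equation of~\eqref{eq:app} means $p=-(\alpha+\beta L)^{-1}\dive u$. If $Qu=\nabla q$ with $q\in L^2_0$, this reads
\begin{equation}\label{eq:kappa}
p_j=\kappa_jq_j,\qquad \kappa_j=\frac{\lambda_j}{\alpha+\beta\lambda_j}\ge\frac{\min(1,\lambda_1)}{\e}.
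\end{equation}
The form $b^\e(u,z):=((\alpha+\beta L)^{-1}\dive u,\dive z)=-(p,\dive z)$ is bounded, symmetric and non-negative on $W$, and it vanishes on $V$. Moreover
\begin{equation}\label{eq:diss}
b^\e(u,u)=\alpha\|p\|_2^2+\beta\|\nabla p\|_2^2=\sum_j\lambda_j\kappa_jq_j^2 .
\end{equation}
The quadratic part of the local energy balance is
\begin{align*}
\E(u,p)={}&\iint\frac{|u|^2}{2}\partial_t\phi+\big(p\,(u-\beta\nabla p)-2(\D u)u\big)\cdot\nabla\phi\\
&-\iint\big(2|\D u|^2+\alpha p^2+\beta|\nabla p|^2\big)\phi-\int_0^T\!\!\int_\Gamma\gamma|u|^2\phi .
\end{align*}

\begin{definition}\label{def:app}
A weak solution of~\eqref{eq:app} is a field $u\in C_w([0,T];L^2)\cap L^2(W)$ with $u(0)=\ue_0$, together with $p=-(\alpha+\beta L)^{-1}\dive u$, such that
\begin{gather}
\frac{d}{dt}(u,z)+a(u,z)+(nl(u,u),z)=(p,\dive z)\quad\text{in }\mathcal D'(0,T),\quad\forall\,z\in W,\label{eq:weak}\\
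\frac12\|u(t)\|_2^2+\int_0^t\big(a(u,u)+b^\e(u,u)\big)\,ds\le\frac12\|u(0)\|_2^2\qquad\forall\,t\in[0,T],\label{eq:ei}\\
\E(u,p)+\iint\frac{|u|^2}{2}u\cdot\nabla\phi\ge0\qquad\forall\,\phi\in C_c^\infty(\R^3\times(0,T)),\ \phi\ge0 .\label{eq:lei}
\end{gather}
\end{definition}

\begin{definition}\label{def:sws}
A pair $u\in C_w([0,T];H)\cap L^2(V)$, $p\in L^1(L^2_0)$ is a weak solution of~\eqref{eq:nse}-\eqref{eq:bc}, suitable up to the boundary, if it satisfies~\eqref{eq:weak}, satisfies~\eqref{eq:ei} without $b^\e$, and
\begin{equation}\label{eq:sws}
\begin{aligned}
\iint2|\D u|^2\phi&+\int_0^T\!\!\int_\Gamma\gamma|u|^2\phi\le\int_\Omega\frac{|u(0)|^2}{2}\phi(0)\\
&+\iint\frac{|u|^2}{2}\partial_t\phi+\Big(\Big(\frac{|u|^2}{2}+p\Big)u-2(\D u)u\Big)\cdot\nabla\phi
\end{aligned}
\end{equation}
for all non-negative $\phi\in C_c^\infty(\R^3\times[0,T))$.
\end{definition}

\begin{remark}
If $\dive u=0$ and either $\phi$ vanishes near $\Gamma$ or $u$ vanishes on $\Gamma$, then
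\begin{equation}\label{eq:Du}
\int_\Omega2|\D u|^2\phi+2(\D u)u\cdot\nabla\phi=\int_\Omega|\nabla u|^2\phi-\frac{|u|^2}{2}\Delta\phi .
\end{equation}
So~\eqref{eq:sws} contains~\eqref{eq:gen}. We pass to the limit for each $\phi$ separately. Hence, if~\eqref{eq:lei} is assumed only for interior test functions as in~\cite{BS}, Theorem~\ref{teo:main} holds with~\eqref{eq:sws} for interior test functions.
\end{remark}

\begin{theorem}\label{teo:ex}
For every $\e>0$ and $\ue_0\in L^2(\Omega)$, system~\eqref{eq:app} has a weak solution.
\end{theorem}
\begin{proof}
This is Leray's construction. Let $J_m$ be the $L^2$ projection on the first $m$ eigenfunctions of the form $(\cdot,\cdot)+a+b^\e$ on $W$. These projections are uniformly bounded on $L^2$ and on $W$. Replace $nl(u,u)$ by $nl(J_mu,u)$ in~\eqref{eq:weak}. Since $(nl(w,u),u)=0$ for $w,u\in W$, the Galerkin method gives solutions $u_m$ bounded in $L^\infty(L^2)\cap L^2(W)$.

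As $J_mu_m\in L^\infty(W)$, we have $\partial_tu_m\in L^2(W')$, so we may test with $u_m$ and $u_m\phi$. This gives~\eqref{eq:ei} and~\eqref{eq:lei} as equalities, with cubic flux $\frac12|u_m|^2J_mu_m$.

The derivatives $\partial_tu_m$ are bounded in $L^{4/3}(W')$. By the Aubin-Lions lemma, along a subsequence, $u_m$ and $J_mu_m$ converge to some $u$ in $L^3(L^3)$, and $u_m(t)\rightharpoonup u(t)$ for every $t$. The pressures converge weakly in $L^2(L^2)$. The field $u_m-\beta\nabla p_m$ converges strongly there, because by~\eqref{eq:kappa} it is the image of $u_m$ under a bounded operator on $L^2$. The dissipative terms are weakly lower semicontinuous, so we can pass to the limit.
\end{proof}

We use two more tools. The first is Bogovski\u\i's linear operator $B:L^2_0\to H^1_0(\Omega)^3$. In a bounded Lipschitz domain it satisfies~\cite{GHH}
\begin{equation}\label{eq:bog}
\dive Bg=g,\qquad\|Bg\|_{1,2}\le C\|g\|_2,\qquad\|Bg\|_2\le C\|g\|_{(H^1)'} .
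\end{equation}
The second combines the embedding $H^1\subset L^{6,2}$ with H\"older's inequality in Lorentz spaces~\cite{ON}:
\begin{equation}\label{eq:lor}
\|\,|u|\,|\zeta|\,\|_2\le C\|u\|_{1,2}\|\zeta\|_{L^{3,\infty}} .
\end{equation}

\section{Uniform estimates for the pressure}\label{sec:ape}
In this section the constants depend only on $\Omega$, $\gamma$ and $T$. The first lemma is an endpoint counterpart of the description of the powers of the Stokes operator in~\cite{MM}. Its proof combines a Piola transform, as in~\cite{EG}, with the variational difference quotient argument of Savar\'e~\cite{Sav}.

\begin{lemma}\label{lem:appr}
For every $\psi\in H^1(\Omega)^3$ and $\delta\in(0,1]$ there is $\psi_\delta\in\V$ such that
\[
\|P\psi-\psi_\delta\|_2+\delta\|\psi_\delta\|_{1,2}\le C\delta^{1/2}[\psi].
\]
\end{lemma}
\begin{proof}
We may assume that $\delta$ is small, since otherwise $\psi_\delta=0$ works. As $\Omega$ is Lipschitz, there are finitely many open sets $U_i$ covering $\overline\Omega$, vectors $\omega_i$ and $c>0$ such that $x+s(\omega_i+y)\in\Omega$ for $x\in\overline\Omega\cap U_i$, $|y|\le c$ and $0<s\le c$. Take non-negative $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i=1$ on $\overline\Omega$, and put
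\[
\Phi_y(x)=x+\delta\Big(y+\sum_i\chi_i(x)\omega_i\Big),\qquad|y|\le c .
\]
For small $\delta$ this is a diffeomorphism of $\R^3$ at distance $O(\delta)$ from the identity in $C^1$. Making the steps $\delta\chi_i(x)(\omega_i+y)$ one after another shows that $\Phi_y(\overline\Omega)\subset\Omega$.

Extend $\xi=P\psi$ by zero. It is divergence-free in $\R^3$. Set
\[
\xi_y=\Big(\frac{\nabla\Phi_y\,\xi}{\det\nabla\Phi_y}\Big)\circ\Phi_y^{-1},\qquad\text{so that}\qquad\int\xi_y\cdot w=\int\xi\cdot(\nabla\Phi_y)^{T}(w\circ\Phi_y).
\]
Choosing gradients for $w$ shows that $\dive\xi_y=0$. Since $\xi_y$ has compact support in $\Omega$, it belongs to $H$. A change of variables gives $\|\xi_y\|_2^2\le(1+C\delta)\|\xi\|_2^2$. Choosing for $w$ an $H^1(\R^3)$ extension of $\psi$ gives
\[
|(\psi,\xi_y-\xi)|\le\|\xi\|_2\,\|(\nabla\Phi_y)^T(w\circ\Phi_y)-w\|_2\le C\delta\|\psi\|_2\|\psi\|_{1,2}.
\]
Because $\xi_y-\xi\in H$, we have $(\xi,\xi_y-\xi)=(\psi,\xi_y-\xi)$. Therefore
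\begin{equation}\label{eq:sav}
\|\xi_y-\xi\|_2^2=\|\xi_y\|_2^2-\|\xi\|_2^2-2(\psi,\xi_y-\xi)\le C\delta[\psi]^2 .
\end{equation}
Let $\varrho\in C_c^\infty(\{|y|<c\})$ have integral one, and set $\psi_\delta=\int\varrho(y)\xi_y\,dy$. Since $\xi_y=\xi_0(\cdot-\delta y)$, this is a mollification of $\xi_0$, and $\psi_\delta\in\V$. Moreover
\[
\psi_\delta-\xi=\int\varrho(y)(\xi_y-\xi)\,dy,\qquad\partial_i\psi_\delta=\frac1\delta\int\partial_i\varrho(y)(\xi_y-\xi)\,dy ,
\]
and~\eqref{eq:sav} concludes the proof.
\end{proof}

The next lemma will be applied both to the approximations and to their limit.

\begin{lemma}\label{lem:dt}
Let $Z=W$ or $Z=V$, and let $b$ be a bounded, symmetric, non-negative bilinear form on $Z$ which vanishes on $\V$. Suppose that $u\in C_w([0,T];L^2)\cap L^2(Z)$ satisfies
\[
\frac d{dt}(u,z)+a(u,z)+b(u,z)+(nl(u,u),z)=0\qquad\forall\,z\in Z .
\]
Then $Pu\in W^{1,1}(0,T;(H^1)')$ and $|\langle\partial_tPu(t),\psi\rangle|\le\Lambda(t)[\psi]$ for all $\psi\in H^1$, where
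\[
\int_0^T\Lambda\,dt\le C\big(\|u(0)\|_2+\|u\|_{L^2(H^1)}+\|u\|_{L^2(H^1)}^2\big)
\]
and $C$ does not depend on $b$.
\end{lemma}
\begin{proof}
The form $(\cdot,\cdot)+a+b$ defines a self-adjoint operator $A\ge1$ with compact resolvent on the $L^2$ closure of $Z$, which contains $H$. For $k\ge0$ let $E_k$ be the projection on the eigenfunctions with eigenvalue in $[4^k,4^{k+1})$. It has finite rank and extends to $L^{3/2}$. We claim that
\begin{gather}
\|E_kP\psi\|_2\le C2^{-k/2}[\psi],\label{eq:c1}\\
\sum_k2^{-k/2}\|E_k\,nl(u,u)\|_2\le C\|u\|_{1,2}^2 .\label{eq:c2}
\end{gather}
Since $b(\psi_\delta,\psi_\delta)=0$, we have $\|E_k\psi_\delta\|_2\le C2^{-k}\|\psi_\delta\|_{1,2}$. Thus~\eqref{eq:c1} follows from Lemma~\ref{lem:appr} with $\delta=2^{-k}$.

For~\eqref{eq:c2}, choose $\zeta_k$ in the range of $E_k$ with $\|\zeta_k\|_2\le1$ and $(nl(u,u),\zeta_k)=\|E_k\,nl(u,u)\|_2$. Since $b\ge0$, the Korn and Sobolev inequalities give $\|\zeta_k\|_6\le C2^k$. Let $\zeta=\sum_{k\le K}2^{-k/2}\zeta_k$. For an integer $m\ge0$, the terms with $k<m$ have a sum of $L^6$ norm at most $C2^{m/2}$. The remaining terms have a sum of $L^2$ norm at most $C2^{-m/2}$. By Chebyshev's inequality,
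\[
|\{|\zeta|>2^{m+1}\}|\le C2^{3m}2^{-6m}+C2^{-m}2^{-2m}\le C2^{-3m}.
\]
As $\Omega$ is bounded, $\|\zeta\|_{L^{3,\infty}}\le C$. Now~\eqref{eq:lor} gives $(nl(u,u),\zeta)\le C\|u\|_{1,2}^2$, and~\eqref{eq:c2} follows as $K\to\infty$.

With $f=u-nl(u,u)$ we have $\partial_tE_ku+AE_ku=E_kf$. By Duhamel's formula,
\[
\|AE_ku(t)\|_2\le4^{k+1}\Big(e^{-4^kt}\|E_ku(0)\|_2+\int_0^te^{-4^k(t-s)}\|E_kf\|_2\,ds\Big).
\]
Hence $\|\partial_tE_ku\|_{L^1(L^2)}\le4\|u(0)\|_2+5\|E_kf\|_{L^1(L^2)}$. By~\eqref{eq:c2}, the function $\Lambda=C\sum_k2^{-k/2}\|\partial_tE_ku\|_2$ satisfies the stated bound. Finally, $(Pu,\psi)=\sum_k(E_ku,E_kP\psi)$, and by~\eqref{eq:c1} this series can be differentiated term by term.
\end{proof}

Let $F_l$, $l\ge0$, be the $L^2$ projection on the span of the $e_j$ with $4^l\le\lambda_j/\lambda_1<4^{l+1}$.

\begin{lemma}\label{lem:p}
Every weak solution of~\eqref{eq:app} has a decomposition $\pe=p'+p''$ with
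\[
\sup_l2^{l/2}\|F_lp'\|_{L^1(L^2)}+\|p''\|_{L^2(L^2)}\le C\big(\|\ue_0\|_2+\|\ue_0\|_2^2\big)=:K_0 .
\]
In particular~\eqref{eq:m1} holds.
\end{lemma}
\begin{proof}
Write $\ue=\ve+\nabla\qe$ with $\ve=P\ue$ and $\qe\in L^2_0$. Take $z=Be_j$ in~\eqref{eq:weak}. Since $(\nabla\qe,Be_j)=-\qe_j$, we obtain from~\eqref{eq:kappa}
\begin{equation}\label{eq:ode}
\frac{d}{dt}\qe_j+\kappa_j\qe_j=\pi^\e_j,\qquad\pi^\e=\pi'+\pi'',
\end{equation}
where $\pi'$ and $\pi''$ are defined, for $g\in L^2_0$, by
\[
(\pi',g)=\langle\partial_t\ve,Bg\rangle+(nl(\ue,\ue),Bg),\qquad(\pi'',g)=a(\ue,Bg).
\]
By~\eqref{eq:ei} and~\eqref{eq:bog}, $\|\pi''\|_{L^2(L^2)}\le C\|\ue_0\|_2$. If $g=F_lg$, then $\|g\|_{(H^1)'}\le C2^{-l}\|g\|_2$, and so $[Bg]\le C2^{-l/2}\|g\|_2$. We apply Lemma~\ref{lem:dt} with $Z=W$ and $b=b^\e$, and use $|(nl(u,u),\psi)|\le C\|u\|_{1,2}^2[\psi]$. This gives
\[
\|F_l\pi'\|_{L^1(L^2)}\le C2^{-l/2}\big(\|\ue_0\|_2+\|\ue_0\|_2^2\big).
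\]
Also $\|F_l\qe(0)\|_2\le C2^{-l}\|\ue_0\|_2$. Solving~\eqref{eq:ode}, we write $\pe_j=\kappa_j\qe_j=p_j'+p_j''$ with
\[
p_j'=\kappa_je^{-\kappa_jt}\qe_j(0)+\kappa_je^{-\kappa_jt}*\pi_j',\qquad p_j''=\kappa_je^{-\kappa_jt}*\pi_j'',
\]
where $*$ is convolution on $(0,t)$. Young's inequality for each $j$ gives $\|p''\|_{L^2(L^2)}\le\|\pi''\|_{L^2(L^2)}$. On the range of $F_l$ the numbers $\kappa_j$ lie in an interval $[\kappa,4\kappa]$, so $\kappa_je^{-\kappa_jt}\le4\kappa e^{-\kappa t}$. Therefore
\[
\|F_lp'\|_{L^1(L^2)}\le4\|F_l\qe(0)\|_2+4\|F_l\pi'\|_{L^1(L^2)}.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
We keep the notation $\ue=\ve+\nabla\qe$ and pass to subsequences without comment.

\emph{Step 1: the velocity.}
By~\eqref{eq:ei}, $\ue$ is bounded in $L^\infty(L^2)\cap L^2(H^1)$. By~\eqref{eq:kappa} and~\eqref{eq:diss}, $\|Q\ue\|_{L^2(L^2)}^2\le C\e$. For $z\in\V$, the function $(\ve,z)=(\ue,z)$ has derivative bounded in $L^2(0,T)$. By the Arzel\`a-Ascoli theorem and density, there is $u\in C_w([0,T];H)$ with $u(0)=Pu_0$ such that
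\begin{equation}\label{eq:cw}
(\ve(t),z)\to(u(t),z)\quad\text{uniformly in }t\in[0,T],\qquad\forall\,z\in L^2 .
\end{equation}
Also $\ue\rightharpoonup u$ in $L^2(W)$. By Rellich's theorem, for each $\eta>0$ there are finitely many $z_i\in L^2$ with $\|z\|_2^2\le\eta\|z\|_{1,2}^2+\sum_i|(z,z_i)|^2$ for all $z\in W$. Applying this to $\ue-u$ gives $\ue\to u$ in $L^2(L^2)$, and~\eqref{eq:m2} follows by interpolation. Consequently $nl(\ue,\ue)\rightharpoonup(u\cdot\nabla)u$ in $L^{4/3}(L^{6/5})$, and $u$ satisfies~\eqref{eq:weak} for $z\in V$, with zero right-hand side.

\emph{Step 2: the pressure and the initial layer.}
By Lemma~\ref{lem:dt} with $Z=V$ and $b=0$, the formula
\[
(p,g)=\langle\partial_tu,Bg\rangle+(nl(u,u),Bg)+a(u,Bg),\qquad g\in L^2_0,
\]
defines $p\in L^1(L^2_0)$. Since $z-B\dive z\in V$ for $z\in W$, the pair $(u,p)$ satisfies~\eqref{eq:weak}.

Let $\Pi_j^\e(t)=\int_0^t\pi_j^\e\,ds$. By~\eqref{eq:cw} and the weak convergences of Step~1, $\Pi^\e_j$ converges uniformly to $\int_0^tp_j\,ds$, which is continuous and vanishes at $0$. Since $\kappa_j\to\infty$, equation~\eqref{eq:ode} gives, for each $j$,
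\begin{equation}\label{eq:layer}
\qe_j(t)-e^{-\kappa_jt}\qe_j(0)=\Pi_j^\e-\kappa_je^{-\kappa_jt}*\Pi_j^\e\to0\quad\text{uniformly on }[0,T].
\end{equation}
Hence, boundedly for $t\in(0,T]$,
\[
\int_0^t\pe_j\,ds=\Pi_j^\e(t)+\qe_j(0)-\qe_j(t)\to\int_0^tp_j\,ds+(q_0)_j .
\]
An integration by parts gives~\eqref{eq:m3} for $g=\theta(t)e_j$ with $\theta\in C^1$. The general case follows from~\eqref{eq:m1} by density.

\emph{Step 3: the energy inequality.}
Fix $t>0$. By~\eqref{eq:layer}, $\qe_j(s/\kappa_j)\to e^{-s}(q_0)_j$ for every $s>0$. By~\eqref{eq:diss} and Fatou's lemma,
\[
\liminf_{\e\to0}\int_0^tb^\e(\ue,\ue)\,ds=\liminf_{\e\to0}\sum_j\lambda_j\int_0^{\kappa_jt}\qe_j(s/\kappa_j)^2\,ds\ge\frac12\|\nabla q_0\|_2^2 .
\]
Thus the energy of $Qu_0$ is dissipated in the initial layer. By~\eqref{eq:ei}, \eqref{eq:cw} and lower semicontinuity,
\begin{equation}\label{eq:eilim}
\frac12\|u(t)\|_2^2+\int_0^ta(u,u)\,ds\le\frac12\|u_0\|_2^2-\frac12\|\nabla q_0\|_2^2=\frac12\|Pu_0\|_2^2 .
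\end{equation}
In particular $u(t)\to Pu_0$ strongly in $L^2$ as $t\to0$.

\emph{Step 4: the local energy inequality.}
Let $0\le\phi\in C_c^\infty(\R^3\times(0,T))$. In~\eqref{eq:lei} we discard the term $(\alpha|\pe|^2+\beta|\nabla\pe|^2)\phi$, which has the good sign. The other terms without pressure pass to the limit by~\eqref{eq:m2} and lower semicontinuity. It remains to show that
\begin{equation}\label{eq:flux}
\int_0^T(\pe,g^\e)\,dt\to\int_0^T(p,g)\,dt,\qquad g^\e=(\ue-\beta\nabla\pe)\cdot\nabla\phi,\quad g=u\cdot\nabla\phi .
\end{equation}
We have
\[
\ue-\beta\nabla\pe=\ve+\sum_j(1-\beta\kappa_j)\qe_j\nabla e_j,\qquad0\le\beta\kappa_j\le1 .
\]
The sum has $L^2$ norm at most $\|Q\ue\|_2$. By~\eqref{eq:layer} it tends to zero weakly in $L^2$, uniformly on $[t_0,T]$ for each $t_0>0$. It follows that $g^\e$ is bounded in $L^\infty(L^2)$ and converges to $g$ in $L^2(L^2)$. The set $\{e_j\nabla\phi(t)\}_{t\in[0,T]}$ is compact in $L^2$, so with~\eqref{eq:cw} we also get $g^\e_j\to g_j$ uniformly on $[0,T]$.

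Let $F_{\le l}=\sum_{i\le l}F_i$ and $F_{>l}=\sum_{i>l}F_i$. Then $F_{\le l}g^\e\to F_{\le l}g$ in $C([0,T];L^2)$, and $g(0)=0$. By~\eqref{eq:m1} and~\eqref{eq:m3},
\[
\int_0^T(\pe,F_{\le l}g^\e)\,dt\to\int_0^T(p,F_{\le l}g)\,dt .
\]
By Lemma~\ref{lem:p},
\[
\limsup_{\e\to0}\Big|\int_0^T(\pe,F_{>l}g^\e)\,dt\Big|\le C2^{-l/2}+C\|F_{>l}g\|_{L^2(L^2)} .
\]
Letting $l\to\infty$ proves~\eqref{eq:flux}, and hence~\eqref{eq:sws} when $\phi$ vanishes near $t=0$.

For general $\phi$, multiply it by $\theta(t/t_0)$, where $\theta$ is smooth and increases from $0$ to $1$ on $[1,2]$, and let $t_0\to0$. The initial term in~\eqref{eq:sws} appears by the strong continuity of $u$ at $0$. The other terms converge because their integrands are integrable. \qed

\section{Arbitrary domains}\label{sec:any}
Let $\Omega$ be any bounded domain, $W=H_0^1(\Omega)^3$, $\alpha=0$ and $\beta=\e$. The Neumann problem for the pressure now means $\e\nabla\pe=Q\ue$, with $\pe(t)\in H^1_{\rm loc}$. In Definition~\ref{def:app} we read $-(p,\dive z)$ as $b^\e(u,z)=\e^{-1}(Qu,Qz)$, and take $\phi$ compactly supported in $\Omega\times(0,T)$. The pressure flux is $\pe P\ue\cdot\nabla\phi$, whose integral does not depend on the normalization of $\pe$. The proof of Theorem~\ref{teo:ex} still applies.

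Let $\Oc\Subset\Omega$ be a $C^2$ domain. For $f\in H^{-1}(\Oc)$, let $Rf\in L^2_0(\Oc)$ be the pressure of the Stokes problem
\[
-\Delta w+\nabla Rf=f,\qquad\dive w=0,\qquad w\in H_0^1(\Oc).
\]
The operator $R$ is bounded, $R\nabla g=g$ for $g\in L^2_0(\Oc)$, and $Rf$ is harmonic if $\dive f=0$. Set
\[
h=-Ru,\qquad U=u+\nabla h,\qquad\pi=R(\Delta u-(u\cdot\nabla)u).
\]
Wolf's inequality requires that, for every such $\Oc$ and all $0\le\phi\in C_c^\infty(\Oc\times(0,T))$,
\begin{equation}\label{eq:wolf}
\iint|\nabla U|^2\phi\le\iint\frac{|U|^2}{2}(\partial_t\phi+\Delta\phi+u\cdot\nabla\phi)+(u\otimes U:\nabla^2h)\phi+\pi U\cdot\nabla\phi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{teo:any}]
Step~1 of Section~\ref{sec:proof}, with test fields in $\V$, uses no regularity of $\Gamma$. For $z\in C_c^\infty(\Omega)^3$,
\[
\Big(\frac d{dt}+\frac1\e\Big)(Q\ue,z)=-\frac d{dt}(\ve,z)-a(\ue,z)-(nl(\ue,\ue),z),
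\]
and the primitive of the right-hand side converges uniformly. As in~\eqref{eq:layer}, we get $Q\ue(\e s)\rightharpoonup e^{-s}Qu_0$. Since $\int_0^tb^\e(\ue,\ue)=\int_0^{t/\e}\|Q\ue(\e s)\|_2^2\,ds$, Fatou's lemma gives~\eqref{eq:eilim} again.

Normalize $\pe$ to have zero mean on $\Oc$. Applying $R$ to the momentum equation gives
\[
\e\partial_t\pe+\pe=\partial_th^\e+\pi^\e,\qquad h^\e=-R\ve,\quad\pi^\e=R(2\dive\D\ue-nl(\ue,\ue)).
\]
Here $\pi^\e\rightharpoonup\pi$ in $L^{4/3}(L^2(\Oc))$. Since $R$ is compact on $L^2(\Oc)$, \eqref{eq:cw} gives $h^\e\to h$ in $C([0,T];L^2(\Oc))$. Let $\eta^\e$ solve $\e\partial_t\eta^\e+\eta^\e=h^\e$ with $\eta^\e(0)=h^\e(0)$. Then $\eta^\e\to h$ in the same space. All these functions are harmonic in $x$, so their space derivatives converge uniformly on the support of $\phi$.

Put $U^\e=\ue+\nabla\eta^\e$ and $\tilde p^\e=\pe-\partial_t\eta^\e$. Then
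\[
\tilde p^\e=e^{-t/\e}\pe(0)+\e^{-1}e^{-t/\e}*\pi^\e\rightharpoonup\pi\quad\text{in }L^{4/3}(t_0,T;L^2(\Oc)),\quad\forall\,t_0>0,
\]
because $\e\pe(0)$ is bounded in $L^2(\Oc)$. Moreover $U^\e-\e\nabla\tilde p^\e=\ve+\nabla h^\e\to U$ in $L^4(L^2_{\rm loc})$.

The pair $(w,r)=(\nabla\eta^\e,-\partial_t\eta^\e)$ is a classical solution of~\eqref{eq:app} without the nonlinear term, so $\E(w,r)=0$. Test the equations for $(\ue,\pe)$ with $(w\phi,r\phi)$, test those for $(w,r)$ with $(\ue\phi,\pe\phi)$, and add. The result identifies the cross term of the quadratic form $\E$:
\[
\E(U^\e,\tilde p^\e)=\E(\ue,\pe)+\iint nl(\ue,\ue)\cdot\nabla\eta^\e\,\phi .
\]
We insert this in~\eqref{eq:lei}, discard $\e|\nabla\tilde p^\e|^2\phi$ and let $\e\to0$. Using~\eqref{eq:Du} for $U$, we find
\[
\iint|\nabla U|^2\phi\le\iint\frac{|U|^2}{2}(\partial_t\phi+\Delta\phi)+\Big(\frac{|u|^2}{2}u+\pi U\Big)\cdot\nabla\phi-(u\cdot\nabla)u\cdot\nabla h\,\phi .
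\]
Integrating the last term by parts and adding $\iint\dive(\frac12|\nabla h|^2u\phi)=0$ gives~\eqref{eq:wolf}.
\end{proof}

\section{The Fourier-Galerkin approximation}\label{sec:gal}
We use the normalized measure on $\T^3$. The solutions of~\eqref{eq:gal} satisfy~\eqref{eq:ei} with equality, so they are global and bounded in $L^\infty(L^2)\cap L^2(H^1)$. We first record a variant of the classical lattice point estimate of Landau and Hlawka~\cite{Hl},
\begin{equation}\label{eq:landau}
\#\{k\in\Z^3:|k|\le r\}=\tfrac43\pi r^3+O(r^{3/2}).
\end{equation}

\begin{lemma}\label{lem:lat}
Let $\chi\in C_c^\infty(\R^3)$ and $\rho>0$. For $y\in[-\pi,\pi]^3$ with $|y|\ge\rho$,
\[
\Big|\sum_{|k|\le N}\chi(k/N)e^{ik\cdot y}\Big|\le CN^{3/2},
\]
where $C$ depends only on $\rho$ and on finitely many Schwartz seminorms of $\chi$.
\end{lemma}
\begin{proof}
Let $f(\xi)=\chi(\xi/N)\mathbf 1_{|\xi|\le N}$. The Fourier transform of the unit ball is $O((1+|x|)^{-2})$, and convolution with $\widehat\chi$ preserves this bound. Hence $|\widehat f(x)|\le CN|x|^{-2}$. Let $f_d$ be a mollification of $f$ at scale $d=N^{-1/2}$. By Poisson summation,
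\[
\Big|\sum_kf_d(k)e^{ik\cdot y}\Big|\le C\sum_{m\in\Z^3}\frac{N}{|2\pi m-y|^2(1+d|2\pi m-y|)^2}\le CN(\rho^{-2}+d^{-1}).
\]
By~\eqref{eq:landau}, there are $O(N^{3/2})$ lattice points with $||k|-N|\le d$, and there $|f-f_d|\le C$. At the other $O(N^3)$ relevant points, $|f-f_d|\le Cd/N$. Thus $\sum_k|f-f_d|(k)\le CN^{3/2}$.
\end{proof}

The heart of the proof is the following decay of the outermost modes.

\begin{lemma}\label{lem:shell}
For every $\ell\in\Z^3$, $\ \|(I-S_N)(e^{i\ell\cdot x}u^N)\|_{L^2(L^\infty)}\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Let $\ell\ne0$ and write $u=u^N$. For a function $\theta$ on $\Z^3$, put $u_\theta=\sum_k\theta(k)\widehat u(k)e^{ik\cdot x}$. We must estimate $u_\theta$ for $\theta=\mathbf 1_\Sigma$, where
\[
\Sigma=\{k\in\Z^3:\ |k|\le N<|k+\ell|\}.
\]
This set lies in the shell $N-|\ell|<|k|\le N$, so $\#\Sigma\le CN^2$. Fix $\eta\in(0,1)$ and an integer $M\ge1$, and let $N$ be large depending on them. The constants $C$ do not depend on $\eta$, $M$ or $N$. If $\theta$ is supported in $|k|\ge N/2$, the Cauchy-Schwarz inequality gives
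\begin{equation}\label{eq:cs}
\|u_\theta\|_\infty\le CN^{-1}\|\theta\|_{\ell^2}\|\nabla u\|_2 .
\end{equation}
For $\theta=\mathbf 1_\Sigma$ this only yields a bound. We split $\mathbf 1_\Sigma$ into a part which is small in $\ell^2$ and a part whose kernel is small in $L^\infty$.

\emph{Step 1: the splitting.}
Take $\chi\in C_c^\infty(\{\xi\cdot\ell>\eta/2\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{|\xi|\le1,\ \xi\cdot\ell\ge\eta\}$. Set
\[
\sigma(k)=\chi(k/N)\mathbf 1_\Sigma(k),\qquad\bar\sigma(k)=\frac1M\sum_{m=0}^{M-1}\sigma(k+m\ell),\qquad\tau=\sigma-\bar\sigma .
\]
A point of $\Sigma$ where $\sigma\ne1$ satisfies $-|\ell|^2/2<k\cdot\ell<\eta N$. Comparing with the volume of this zone of the shell, there are at most $C\eta N^2$ such points. The sets $\Sigma-m\ell$ are disjoint by convexity of the ball, so $\|\bar\sigma\|_{\ell^2}^2\le CN^2/M$. By~\eqref{eq:cs},
\begin{equation}\label{eq:small}
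\|u_{\mathbf 1_\Sigma}-u_\tau\|_{L^2(L^\infty)}\le C(\eta^{1/2}+M^{-1/2}).
\end{equation}
If $\sigma(k)\ne0$ and $0\le m<M$, then $|k-m\ell|^2\le|k|^2-m\eta N+m^2|\ell|^2\le N^2$. Hence $\tau$ is supported in $N-M|\ell|\le|k|\le N$. Also $\|\tau\|_{\ell^2}\le CN$.

\emph{Step 2: the kernel.}
Let $\mathcal R(k)$ be the symbol of $P$ or of $Q$. It is smooth away from $0$ and homogeneous of degree zero. We claim that
\begin{equation}\label{eq:ker}
K(y):=\sum_k\tau(k)\mathcal R(k)e^{ik\cdot y}\qquad\text{satisfies}\qquad N^{-2}\|K\|_\infty\to0 .
\end{equation}
Let $K_\sigma(y)=\sum_k\sigma(k)\mathcal R(k)e^{ik\cdot y}$. Since $|\mathcal R(k)-\mathcal R(k-m\ell)|\le CM/N$ on $\Sigma$,
\[
K(y)=\Big(1-\frac1M\sum_{m=0}^{M-1}e^{-im\ell\cdot y}\Big)K_\sigma(y)+O(MN).
\]
For $|y|\le\rho$ this gives $|K(y)|\le CM\rho N^2+CMN$.

Where $\chi(k/N)\ne0$ we have $|k+\ell|>|k|$, and so $\mathbf 1_\Sigma=\mathbf 1_{|k|\le N}-\mathbf 1_{|k+\ell|\le N}$. Thus Lemma~\ref{lem:lat}, applied to $\chi\mathcal R$ and to its translate by $\ell/N$, gives $|K_\sigma(y)|\le C_{\eta,\rho}N^{3/2}$ for $y\in[-\pi,\pi]^3$ with $|y|\ge\rho$. Hence $\limsup N^{-2}\|K\|_\infty\le CM\rho$ for every $\rho>0$, which is~\eqref{eq:ker}.

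\emph{Step 3: the equation.}
Let $w=Pu$ and $\mu(s)=s^2$, or $w=Qu$ and $\mu(s)=2s^2+\e_N^{-1}$. The second case is needed only if $\e_N>0$. With the corresponding symbol $\mathcal R$,
\[
\partial_t\widehat w(k)+\mu(|k|)\widehat w(k)=-\mathcal R(k)\,\widehat{nl(u,u)}(k),\qquad|k|\le N .
\]
Put $\mu_N=\mu(N)\ge N^2$. On the support of $\tau$ we have $|\mu_N-\mu(|k|)|\le C\mu_NM/N$. Therefore, by~\eqref{eq:cs},
\[
\|(\partial_t+\mu_N)w_\tau\|_\infty\le\|K\|_\infty\|nl(u,u)\|_1+C\mu_N\frac MN\|\nabla u\|_2 .
\]
Moreover $\|w_\tau(0)\|_\infty\le CN\|(I-S_{N/2})u_0\|_2$. Duhamel's formula and Young's inequality in time give
\[
\|w_\tau\|_{L^2(L^\infty)}\le C\|(I-S_{N/2})u_0\|_2+\frac{\|K\|_\infty}{N^2}\|nl(u,u)\|_{L^2(L^1)}+\frac{CM}{N}\|\nabla u\|_{L^2(L^2)} .
\]
The right-hand side tends to zero by~\eqref{eq:ker}. Thus $u_\tau\to0$ in $L^2(L^\infty)$. We conclude from~\eqref{eq:small} by letting $\eta\to0$ and $M\to\infty$.
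\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:gal}]
Step~1 of Section~\ref{sec:proof}, with divergence-free trigonometric polynomials as test fields, gives~\eqref{eq:m2} and~\eqref{eq:cw}. The limit is a Leray-Hopf solution, and $Pu^N\to u$ in $L^4(L^2)$.

Define $\pi^N$, with zero mean, by $\nabla\pi^N=-QS_N\,nl(u^N,u^N)$. It is bounded in $L^{4/3}(L^2)$. If $\e_N=0$, then $p^N=\pi^N$. Otherwise $Qu^N=\e_N\nabla p^N$ and $Qu^N(0)=0$, so
\[
p^N(t)=\frac1{\e_N}\int_0^te^{-(t-s)/\e_N}e^{2(t-s)\Delta}\pi^N(s)\,ds .
\]
In both cases $p^N$ is bounded in $L^{4/3}(L^2)$. A weak limit $p$ is the pressure of $u$. It solves $-\Delta p=\dive\dive(u\otimes u)$, and so belongs to $L^{5/3}(\T^3\times(0,T))$.

Let $\phi\ge0$ be a trigonometric polynomial in $x$ with coefficients in $C_c^\infty(0,T)$. Testing~\eqref{eq:gal} with $u^N\phi$ gives, with $\alpha=0$ and $\beta=\e_N$,
\[
\E(u^N,p^N)+\iint\frac{|u^N|^2}{2}u^N\cdot\nabla\phi=-\iint nl(u^N,u^N)\cdot(I-S_N)(u^N\phi).
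\]
The right-hand side tends to zero by Lemma~\ref{lem:shell}, since $nl(u^N,u^N)$ is bounded in $L^2(L^1)$. On the left, the pressure flux is $\iint p^NPu^N\cdot\nabla\phi$, which converges to $\iint pu\cdot\nabla\phi$. The other terms are handled as in Step~4 of Section~\ref{sec:proof}. With~\eqref{eq:Du} we obtain~\eqref{eq:gen} tested against $\phi$. Fej\'er means in $x$ extend this to all non-negative $\phi\in C_c^\infty(\T^3\times(0,T))$.
\end{proof}

\end{document}
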